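\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,tikz-cd}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\eps}{\boldsymbol{\varepsilon}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\pd}{\mathrm{pd}}
\newcommand{\vpd}{\mathrm{vpd}}
\newcommand{\cidim}{\mathrm{CI}\text{-}\mathrm{dim}}
\newcommand{\ucidim}{\mathrm{CI}^{*}\text{-}\mathrm{dim}}
\newcommand{\strict}{\;\begin{array}{c}\Rightarrow\\[-6pt]\nLeftarrow\end{array}\;}
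\newcommand{\property}[2]{\par\medskip\noindent\textbf{(#1): #2.}}
\newcommand{\pr}[1]{(\textbf{#1})}

\begin{document}

\title{Universality of complete intersection dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the finiteness of complete intersection dimension can encode an arbitrary lifting problem for polynomial equations. As a consequence, virtual projective dimension, upper complete intersection dimension and complete intersection dimension are pairwise different, and the first two do not localize. The closed fibre of a quasi-deformation can always be made Gorenstein, but not always a complete intersection, and local homomorphisms of finite complete intersection dimension are not closed under composition. We also determine all the implications between reasonably, feebly and moderately complete intersection homomorphisms.
\end{abstract}

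\maketitle
\setcounter{section}{-1}
\tableofcontents

\section{Introduction}

The subject of this paper is the flat extension that appears in the definition of complete intersection dimension. A \emph{quasi-deformation} of a noetherian local ring $R$ is a diagram of local homomorphisms $R\to R'\leftarrow Q$ in which the first map is flat and the second is surjective with kernel generated by a regular sequence. We call it \emph{adapted} to a finitely generated $R$-module $M$ if $\pd_Q(M\otimes_RR')<\infty$. Three finiteness conditions rest on this notion. When the residue field of $R$ is infinite, they ask for an adapted quasi-deformation such that:
\begin{enumerate}
\item[(a)] $R'=\widehat R$ (finite \emph{virtual projective dimension} $\vpd_RM$, \cite{Avpd});
\item[(b)] the closed fibre of $R\to R'$ is regular (finite \emph{upper complete intersection dimension} $\ucidim_RM$, \cite{Tak});
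\item[(c)] nothing more is required (finite \emph{complete intersection dimension} $\cidim_RM$, \cite{AGP}).
\end{enumerate}
Plainly (a) $\Rightarrow$ (b) $\Rightarrow$ (c). Condition (c) passes to localizations, at the cost of an extension $R'$ over which there is no control. This raises four questions, which to the best of our knowledge have remained open since the definitions were made:
\begin{enumerate}
\item[(i)] Are the three conditions different?
\item[(ii)] Do (a) and (b) pass to localizations?
\item[(iii)] How far can the closed fibre in (c) be improved?
\item[(iv)] Are the local homomorphisms of finite complete intersection dimension \cite{BM,SW} closed under composition?
\end{enumerate}

Concerning (iii), it is known that the fibre can be taken artinian \cite{SW}. The ideals of infinite complete intersection dimension found in \cite{AHS,KSV} are detected by the homotopy Lie algebra. That obstruction rules out (a), (b) and (c) at once, so it cannot separate them. Meanwhile (b) continues to be used as a separate hypothesis, for instance in \cite{DFG}.

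The same questions underlie the work of Alvite and Majadas \cite{AM}. They look for classes of homomorphisms that contain all maps between complete intersection rings, and along which the complete intersection, Gorenstein and Cohen-Macaulay properties ascend and descend. They propose three classes, called \emph{rci}, \emph{fci} and \emph{mci}, lying between the complete intersection (\emph{ci}) and the quasi-complete intersection (\emph{qci}) homomorphisms. The first two are modelled on (b) and (c). They leave open whether \emph{fci} implies \emph{rci} or \emph{mci}, and they obtain descent of the Cohen-Macaulay property along \emph{fci} homomorphisms only under a finiteness hypothesis.

Our aim is to answer all of these questions. The main tool is the following result, stated more precisely as Theorem \ref{universality}.

\begin{mainthm}
Let $A$ be a local ring with infinite residue field, and $a$ a solution in $A$ of a finite system of polynomial equations with integer coefficients. There is a flat local homomorphism $A\to R$ with the following property. For every finitely generated $A$-module $M$, one has $\cidim_R(M\otimes_AR)<\infty$ if and only if there is a quasi-deformation $A\to A'\leftarrow P$ adapted to $M$ such that $a$ lifts from $A'$ to a solution in $P$. Up to completion, the same closed fibres occur on both sides.
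\end{mainthm}

The ring $R$ is built in \S\ref{secRings} and the theorem is proved in \S\ref{secUniv}. Suitable choices of equations then give the following answers.
\begin{enumerate}
\item[(i)] The three conditions are different. There is even a ring over which (b) forces finite projective dimension, while (c) does not (Theorems \ref{separation} and \ref{localization}).
\item[(ii)] Neither (a) nor (b) localizes. For (a) this happens already for algebras essentially of finite type over any infinite field (Theorem \ref{localization}).
\item[(iii)] The closed fibre cannot always be taken to be a complete intersection (Theorem \ref{noCI}). On the other hand, a separate argument shows that it can always be taken artinian and Gorenstein (Theorem \ref{gorFibre}).
\item[(iv)] No; and neither \emph{rci} nor \emph{fci} homomorphisms are closed under composition (Theorem \ref{composition}).
\end{enumerate}
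In \S\ref{secClasses} we also prove that every \emph{fci} homomorphism is \emph{mci}, which removes the finiteness hypothesis mentioned above. The classes of \cite{AM} therefore form a chain (Proposition \ref{summary}):
\[
ci\strict rci\strict fci\strict mci\;\Rightarrow\; qci.
\]

The encoding of equations by plane configurations is due to Mn\"ev \cite{Mnev}, and in the form we need to Lafforgue \cite{Laf}. The idea of using it to produce arbitrary deformation spaces is Vakil's \cite{Vak}; see also Jelisiejew \cite{Jel} for finite algebras. Those results concern deformations of a fixed object over a base. In a quasi-deformation the ring is first replaced by an unknown flat extension, and what is new here is a ring from which the configuration can be recovered in spite of this. Our rings are not Cohen-Macaulay, and we do not decide whether the theorem has an analogue with Cohen-Macaulay fibres. The converse of the last arrow in the chain is not treated here.

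\section{Preliminaries}

Rings are commutative. Unless stated otherwise, local rings are noetherian and modules over them are finitely generated. The maximal ideal of a local ring $A$ is $\m_A$. Andr\'e-Quillen homology $\HH_n(A,B,-)$ appears only in \S\ref{secClasses}, where we use its standard properties \cite{An} as listed in \cite[\S1]{AM}. The other results that we need are collected here.

\property{QD}{Quasi-deformations} The \emph{closed fibre} of $A\to A'\leftarrow P$ is $A'/\m_AA'$. The quasi-deformation is \emph{complete} if $P$ is. Completing $P$ and $A'$ preserves the modules to which it is adapted, and completes the closed fibre. If $M\neq0$ and $\cidim_AM<\infty$, then $\cidim_AM=\mathrm{depth}\,A-\mathrm{depth}\,M$ \cite[1.4]{AGP}.

\property{BC}{Base change} Let $A\to A'\leftarrow P$ and $A\to A''\leftarrow Q$ be quasi-deformations. Let $P\to Q$ be a local homomorphism that sends a regular sequence generating the first kernel to a regular sequence generating the second, and induces an $A$-algebra map $A'\to A''$. If the first quasi-deformation is adapted to $M$, then so is the second. Indeed,
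\[
(M\otimes_AA')\otimes^{\mathbf L}_PQ\simeq(M\otimes_AA')\otimes^{\mathbf L}_{A'}A''\simeq M\otimes_AA''.
\]

\property{RS}{Regular sequences} (\cite[1.1.6, 1.6.19]{BH}) Let $\eps$ be a regular sequence in the maximal ideal of $Q$ and $N\ne0$ a $Q$-module. Then $\eps$ is $N$-regular if and only if $\Tor^Q_1(N,Q/(\eps))=0$, and in that case $\Tor_i^Q(N,Q/(\eps))=0$ for all $i>0$. Permutations of $N$-regular sequences are $N$-regular.

\property{G}{Gulliksen's theorem} (\cite[1.4.9]{GL}) Let $\fb$ be a proper ideal of finite projective dimension in a local ring $P$. If the first Koszul homology module of a finite generating set of $\fb$ is free over $P/\fb$, then $\fb$ is generated by a regular sequence.

\property{N}{Nagata's theorem} (\cite[2.2.3]{Aifr}) Let $\eps$ be a $Q$-regular sequence that is linearly independent in $\m_Q/\m_Q^2$. A $Q/(\eps)$-module of finite projective dimension over $Q$ has finite projective dimension over $Q/(\eps)$.

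\property{LM}{Lifting of modules} (\cite[1.7]{ADS}) Let $Q$ be complete, $\eps$ a $Q$-regular sequence, and $D\neq 0$ a $Q/(\eps)$-module with $\Ext^2_{Q/(\eps)}(D,D)=0$. Then $D\cong\widetilde D/\eps\widetilde D$ for a $Q$-module $\widetilde D$ on which $\eps$ is regular.

\property{PF}{Parafactoriality} (\cite[XI.3.13]{SGA2}) On the punctured spectrum of a complete local complete intersection of dimension at least $4$, every invertible sheaf is trivial.

\property{CF}{Cohen factorizations} (\cite[1.1]{AFH}) For every local homomorphism $A\to B$, the map $A\to\widehat B$ has a \emph{regular factorization} $A\to S\to\widehat B$: the first map is flat and local with regular closed fibre, and the second is surjective. One can take $S$ complete, and then one speaks of a \emph{Cohen factorization}.

\property{MU}{Mn\"ev universality} (\cite[Th\'eor\`eme I.14]{Laf}; see also \cite{LV} and \cite[\S5]{Car}) Let $\mathsf C$ be a simple matroid of rank $3$ on $\{1,\dots,m\}$. Thus the three-element subsets are divided into bases and dependent triples, and any two elements lie in a basis. A \emph{realization} of $\mathsf C$ over a local ring $A$ is a family $\ell=(\ell_1,\dots,\ell_m)$ of linear forms in $A[z_1,z_2,z_3]$ such that $\det(\ell_i,\ell_j,\ell_h)$ is a unit for each basis $\{i,j,h\}$, and is zero for each dependent triple. Two realizations are \emph{equivalent} if they differ by an element of $\mathrm{GL}_3(A)$ and by multiplying each form by a unit.

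For every affine scheme $X$ of finite type over $\ZZ$, there are such a matroid $\mathsf C$, an integer $N$ and an open subscheme $U\subseteq X\times\mathbb A^N$ mapping onto $X$, such that $U$ is the scheme of realizations of $\mathsf C$ up to equivalence. In particular, for local rings $A$ there is a bijection between $U(A)$ and the set of equivalence classes of realizations over $A$, natural with respect to all ring homomorphisms.

\section{Rings attached to plane configurations}\label{secRings}

In this section and the next, $X$ is an affine scheme of finite type over $\ZZ$, and $\mathsf C$ and $U$ are as in \pr{MU}. We number the elements of $\mathsf C$ so that $\{1,2,3\}$ is a basis. The image of a realization under a ring homomorphism is denoted by the same letter.

\begin{defn}
A realization over a local ring $A$ \emph{encodes} $a\in X(A)$ if the corresponding point of $U(A)$ projects to $a$.
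\end{defn}

\begin{lem}\label{encode}
\leavevmode
\begin{enumerate}
\item[(i)] If $A$ has infinite residue field, every $a\in X(A)$ is encoded by some realization.
\item[(ii)] Let $P\to A'$ be a surjection of local rings, and $\ell$ a realization over $A'$ that encodes $a$. Then $\ell$ lifts to a realization over $P$ if and only if $a$ lifts to $X(P)$.
\end{enumerate}
\end{lem}
\begin{proof}
Since $U$ is open, a point of $X\times\mathbb A^N$ with values in a local ring belongs to $U$ as soon as its reduction to the residue field does.

(i). Let $k$ be the residue field. The fibre of $U$ over the image of $a$ in $X(k)$ is a non-empty open subset of $\mathbb A^N_k$, so it has a $k$-point. Any lift $b\in A^N$ of that point gives $(a,b)\in U(A)$.

(ii). Necessity follows from naturality. Conversely, let $(a,b)\in U(A')$ be the class of $\ell$. A lift of $a$, together with any lift of $b$, is a point of $U(P)$. It gives a realization over $P$ whose image is equivalent to $\ell$. Invertible matrices and units lift from $A'$ to $P$, so we can make the image equal to $\ell$.
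\end{proof}

\begin{defn}
For a realization $\ell$ over a local ring $A$, set
\[
G(A,\ell)=\frac{A[z_1,z_2,z_3,\,y_1,\dots,y_m,\,y'_1,\dots,y'_m]}{(\ell_iy_i,\ \ell_iy'_i\ :\ 1\le i\le m)},
\]
and let $R(A,\ell)$ be its localization at the maximal ideal $(\m_A,z,y,y')$.
\end{defn}

The ring $G(A,\ell)$ commutes with base change. Hence $R(A/I,\ell)=R(A,\ell)/IR(A,\ell)$ for a proper ideal $I$ of $A$. For a prime $\mathfrak q$ of $A$, the ring $R(A_{\mathfrak q},\ell)$ is the localization of $R(A,\ell)$ at $(\mathfrak q,z,y,y')$.

\begin{lem}\label{structure}
Let $R=R(A,\ell)$.
\begin{enumerate}
\item[(i)] The map $A\to R$ is flat and local. Moreover $R/(y,y')=A[z]_{(\m_A,z)}$ and $R/(z,y,y')=A$.
\item[(ii)] The sequence $y_i,y_i'$ is regular on $R/\ell_iR$.
\item[(iii)] For $J\subseteq\{1,\dots,m\}$, the annihilator of $\prod_{j\in J}y_j$ is $(\ell_j:j\in J)$.
\item[(iv)] The annihilator of $\ell_1\cdots\ell_m$ is $(y,y')$.
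\end{enumerate}
\end{lem}
\begin{proof}
It suffices to argue in $G=G(A,\ell)$. For a monomial $\mu$ in the variables $y,y'$, let $J(\mu)$ be the set of indices $j$ such that $y_j$ or $y_j'$ divides $\mu$. Then
\[
G=\bigoplus_\mu\ \big(A[z]/(\ell_j:j\in J(\mu))\big)\,\mu .
\]
If $J$ contains a basis, then $(\ell_j:j\in J)=(z)$. If $J$ contains no basis and $i,j\in J$ are distinct, then $\ell_i,\ell_j$ are part of a basis of the linear forms. The vanishing of the determinants then shows that they span all the $\ell_h$ with $h\in J$. If $J$ has at most one element, its forms are again part of a basis. So every summand is a polynomial ring over $A$, and (i) follows.

The ring $G/\ell_iG$ is a polynomial ring in $y_i,y_i'$ over a subring, which gives (ii). Multiplication by $\prod_{j\in J}y_j$ sends distinct summands to distinct summands. On the summand of $\mu$, it is the quotient map by $(\ell_j:j\in J)$. This gives (iii). Finally, $\ell_1\cdots\ell_m$ kills every summand with $\mu\ne1$ and is a non-zerodivisor on $A[z]$, which gives (iv).
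\end{proof}

\section{The universality theorem}\label{secUniv}

In the next two lemmas, $Q$ is a local ring, $\fe$ is an ideal generated by a regular sequence $\eps$ in $\m_Q$, and $R'=Q/\fe$. The first one is a form of the rigidity of the singularity consisting of a plane and a line.

\begin{lem}\label{block}
Assume that $Q$ is complete. Let $\lambda,y,y'\in\m_{R'}$ be such that $\lambda y=\lambda y'=0$ and $y,y'$ is a regular sequence on $R'/\lambda R'$. Then they have lifts $L,Y,Y'\in Q$ with $LY=LY'=0$.
\end{lem}
\begin{proof}
Suppose that we have lifts for which $h=LY$ and $h'=LY'$ lie in $\fe^n$. Any lifts will do for $n=1$. The $R'$-module $E=\fe^n/\fe^{n+1}$ is free, so the Koszul complex of $y,y'$ on $E/\lambda E$ is exact in degree one. Since $Y'h=Yh'$, there are $\delta,\eta,\eta'\in\fe^n$ with
\[
h\equiv Y\delta+L\eta,\qquad h'\equiv Y'\delta+L\eta'\pmod{\fe^{n+1}}.
\]
As $2n\ge n+1$, the products $(L-\delta)(Y-\eta)$ and $(L-\delta)(Y'-\eta')$ lie in $\fe^{n+1}$. Repeating this step produces convergent sequences, and their limits are the required lifts.
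\end{proof}

\begin{lem}\label{annihilator}
Let $s\in\m_Q$ and let $\fb$ be a proper ideal of $Q$ such that $s\fb=0$ and $(0:_{R'}s)=\fb R'$. Then $(0:_Qs)=\fb$, and $\eps$ is regular on $Q/\fb$.
\end{lem}
\begin{proof}
Put $\mathfrak a=(0:_Qs)$, so that $\fb\subseteq\mathfrak a\subseteq\fb+\fe$. We have
\[
\Tor_1^Q(Q/sQ,R')\cong(0:_{R'}s)/\mathfrak aR'=0.
\]
By \pr{RS} the higher Tor modules vanish as well. Since $Q/\mathfrak a\cong sQ$, this gives $\Tor_1^Q(Q/\mathfrak a,R')=0$, that is, $\mathfrak a\cap\fe=\fe\mathfrak a$. Therefore $\mathfrak a=\fb+\fe\mathfrak a$, and $\mathfrak a=\fb$ by Nakayama's lemma. The last assertion follows from \pr{RS}.
\end{proof}

\begin{prop}\label{descent}
Let $R=R(A,\ell)$ and let $R\to R'\leftarrow Q$ be a complete quasi-deformation, with kernel generated by the regular sequence $\eps$. Put $A'=R'/(z,y,y')R'$. Then $Q$ has a quotient ring $P$ such that:
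\begin{enumerate}
\item[(i)] $\eps$ is $P$-regular and $P/\eps P=A'$;
\item[(ii)] $\ell$ lifts from $A'$ to a realization over $P$.
\end{enumerate}
The diagram $A\to A'\leftarrow P$ is a complete quasi-deformation with the same closed fibre as the given one.
\end{prop}
\begin{proof}
After a linear change of coordinates we may assume that $\ell_i=z_i$ for $i=1,2,3$. Since $R'$ is flat over $R$, assertions (ii)--(iv) of Lemma \ref{structure} hold in $R'$. Applying Lemma \ref{block} separately for each $i$, we obtain lifts $L_i,Y_i,Y_i'\in Q$ of $\ell_i,y_i,y_i'$ with
\[
L_iY_i=L_iY'_i=0 .
\]

We first show that the incidences persist in $Q$. Let $\{i,j,h\}$ be a dependent triple. By Lemma \ref{structure} (iii), the annihilator of $y_iy_jy_h$ in $R'$ is $(\ell_i,\ell_j,\ell_h)=(\ell_i,\ell_j)$. So Lemma \ref{annihilator} applies to $s=Y_iY_jY_h$ and $\fb=(L_i,L_j)$. As $L_h$ also kills $s$, we get
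\begin{equation}\label{incidence}
L_h\in(L_i,L_j).
\end{equation}
The same argument with $s=Y_1\cdots Y_m$ and $\fb=(L_1,L_2,L_3)$ shows that every $L_h$ lies in $(L_1,L_2,L_3)$.

Next we construct $P$. By Lemma \ref{structure} (iv), we can apply Lemma \ref{annihilator} to $s=L_1\cdots L_m$ and $\fb=(Y,Y')$. Thus $\eps$ is regular on $Q_1=Q/(Y,Y')$. The ring $S'=Q_1/\eps Q_1=R'/(y,y')R'$ is flat over $A[z]_{(\m_A,z)}$, so $z_1,z_2,z_3$ is regular on it. Hence $\eps,L_1,L_2,L_3$ is a $Q_1$-regular sequence, in any order. Put
\[
I=(L_1,L_2,L_3)Q_1,\qquad P=Q_1/I .
\]
Then (i) holds, and $I/I^2$ is a free $P$-module with basis $L_1,L_2,L_3$.

Identify $I/I^2$ with the linear forms in $P[z_1,z_2,z_3]$ by $L_i\mapsto z_i$ for $i=1,2,3$. For each $h$, let $\tilde\ell_h$ be the class of $L_h$. The $A'$-module $(z)S'/(z)^2S'$ is free on $z_1,z_2,z_3$, and $L_h$ maps to the class of $\ell_h$ in it. So $\tilde\ell_h$ lifts $\ell_h$. In particular, the determinants attached to bases are units in $P$. Those attached to dependent triples vanish by \eqref{incidence}. This proves (ii).

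Finally, $A\to A'$ is the base change of $R\to R'$ along $R\to R/(z,y,y')=A$. It is therefore flat, with the same closed fibre.
\end{proof}

\begin{thm}\label{universality}
Let $A$ be a local ring, $\ell$ a realization over $A$ that encodes $a\in X(A)$, and $R=R(A,\ell)$. For an $A$-module $M$ and a complete local ring $F$, the following are equivalent:
\begin{enumerate}
\item[(i)] There is a complete quasi-deformation $R\to R'\leftarrow Q$ with closed fibre $F$, adapted to $M\otimes_AR$.
\item[(ii)] There is a complete quasi-deformation $A\to A'\leftarrow P$ with closed fibre $F$, adapted to $M$, such that the image of $a$ in $X(A')$ lifts to $X(P)$.
\end{enumerate}
The equivalence remains true if one requires $R'=\widehat R$ in \textup{(i)} and $A'=\widehat A$ in \textup{(ii)}. When \textup{(i)} holds, $P$ can be taken to be a quotient of $Q$.
\end{thm}
\begin{proof}
Observe that $R\to R'\leftarrow Q$ is adapted to $M\otimes_AR$ if and only if the quasi-deformation $A\to R'\leftarrow Q$ is adapted to $M$.

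(i) $\Rightarrow$ (ii). Take $A\to A'\leftarrow P$ from Proposition \ref{descent}. It is adapted to $M$ by \pr{BC}, applied to $Q\to P$. The point $a$ lifts by Lemma \ref{encode} (ii). If $R'=\widehat R$, then $A'=\widehat A$.

(ii) $\Rightarrow$ (i). By Lemma \ref{encode} (ii), $\ell$ lifts from $A'$ to a realization $\tilde\ell$ over $P$. Let $Q$ and $R'$ be the completions of $R(P,\tilde\ell)$ and $R(A',\ell)$. Since $Q$ is flat over $P$, a regular sequence $\eps$ generating the kernel of $P\to A'$ is $Q$-regular, and $Q/\eps Q=R'$. The map $R\to R'$ is obtained from $A\to A'$ by base change, localization and completion, so it is flat. Its closed fibre is $F$. The resulting quasi-deformation is adapted by \pr{BC}, applied to $P\to Q$. If $A'=\widehat A$, then $R'=\widehat R$.
\end{proof}

Together with Lemma \ref{encode} (i), this proves the theorem stated in the introduction.

\section{Virtual projective dimension and upper complete intersection dimension}

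In all our applications, $A$ is obtained by adjoining variables of square zero to a local ring. The adapted quasi-deformations of such a ring have a simple form.

\begin{lem}\label{squares}
Let $D$ be a local ring and $A=D[x_1,\dots,x_c]/(x_1^2,\dots,x_c^2)$. Let $A\to A'\leftarrow P$ be a quasi-deformation adapted to $A/(x)$, and let $\tilde x_i\in P$ be any lifts of the $x_i$. Then $P\to A'$ factors through a quotient $\bar P$ of $P$ on which $\tilde x_1,\dots,\tilde x_c$ is a regular sequence, and such that $A'=\bar P/(\tilde x_1^2,\dots,\tilde x_c^2)$.
\end{lem}
\begin{proof}
Let $\fe=(\eps)$ be the kernel of $P\to A'$, with $\eps$ regular. Let $K$ be the Koszul complex over $P$ on $\tilde x,\eps$, with corresponding basis elements $e_i,f_j$ of $K_1$. It is quasi-isomorphic to the Koszul complex on $x$ over $A'$. The first Koszul homology of $x$ over $A$ is free over $D$ on the classes of the cycles $x_ie_i$. By flatness, $\HH_1(K)$ is free over $A'/(x)$ on the same classes. As $\pd_PA'/(x)<\infty$, the ideal $(\tilde x,\eps)$ is generated by a regular sequence, by \pr{G}.

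After a change of basis, $K$ is therefore the Koszul complex on a regular sequence followed by zeros. It follows that every cycle in $\m_PK_1$ has its class in $\m_P\HH_1(K)$.

Now suppose that $\sum\alpha_i\tilde x_i^2=\sum\beta_j\varepsilon_j$ with all $\beta_j\in\m_P$. Then $\sum\alpha_i\tilde x_ie_i-\sum\beta_jf_j$ is a cycle in $\m_PK_1$ with class $\sum\alpha_i[x_ie_i]$. So all $\alpha_i$ lie in $\m_P$. Thus the elements $\tilde x_i^2$ are part of a minimal generating set of $\fe$, and such a set is a regular sequence. Let $\bar P$ be the quotient of $P$ by the remaining members of that set.
\end{proof}

\begin{thm}\label{separation}
Let $k$ be an infinite field. There are a local ring $R$, essentially of finite type over $k$, and an element $x\in R$ with $(0:x)=xR$, such that:
\begin{enumerate}
\item[(i)] $\cidim_R(R/xR)=0$ and $\pd_R(R/xR)=\infty$;
\item[(ii)] every $R$-module $N$ with $\ucidim_RN<\infty$ has finite projective dimension.
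\end{enumerate}
In particular, $\ucidim_R(R/xR)=\vpd_R(R/xR)=\infty$.
\end{thm}
\begin{proof}
Let $A=k[x]/(x^2)$, let $X$ be defined by
\begin{equation}\label{cusp}
w^2=x^7,
\end{equation}
and let $a=(x,0)\in X(A)$. Take any realization $\ell$ that encodes $a$, and put $R=R(A,\ell)$. Since $R$ is flat over the artinian ring $A$, we have $(0:x)=xR$, $\pd_R(R/xR)=\infty$ and $\mathrm{depth}\,R/xR=\mathrm{depth}\,R$.

(i). Let $P=k[[x,t]]/(t^2-x^3)$. Then $P/(x^2)=A[t]/(t^2)$ is flat over $A$, the module $P/(x)$ has projective dimension one over $P$, and $(x,x^2t)\in X(P)$ lifts $a$. Now apply Theorem \ref{universality} and \pr{QD}.

(ii). Let $R\to R'\leftarrow Q$ be a complete quasi-deformation with regular closed fibre $F$, and with kernel generated by the regular sequence $\eps=\varepsilon_1,\dots,\varepsilon_e$. By \pr{N} and flat descent of finite projective dimension, it suffices to show that $\eps$ is linearly independent in $\m_Q/\m_Q^2$.

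Let $A\to A'\leftarrow P$ be as in Proposition \ref{descent}, and let $(\tilde x,\tilde w)\in X(P)$ lift $a$. As $A'/xA'=F$ is regular of dimension $\dim A'$, we have $\mathrm{edim}\,A'\le\dim A'+1$. Suppose that $\eps$ is linearly dependent in $\m_Q/\m_Q^2$. Then it is so in $\m_P/\m_P^2$, and
\[
\mathrm{edim}\,P\le\mathrm{edim}\,A'+e-1\le\dim A'+e=\dim P .
\]
So $P$ is regular, and $A\to A'\leftarrow P$ is adapted to $A/(x)$. In the ring $\bar P$ of Lemma \ref{squares}, the element $\tilde x$ is a non-zerodivisor and $\bar P/(\tilde x)=F$. Hence $\bar P$ is regular and $\tilde x$ is a prime element of it. This contradicts $\tilde w^2=\tilde x^7$.
\end{proof}

\begin{thm}\label{localization}
Let $k$ be an infinite field.
\begin{enumerate}
\item[(i)] There are a local ring $R$, essentially of finite type over $k$, an $R$-module $M$ and a prime $\p$ such that
\[
\vpd_RM<\infty,\qquad \vpd_{R_\p}M_\p=\infty,\qquad \ucidim_{R_\p}M_\p<\infty .
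\]
\item[(ii)] There are a local ring $R$ with residue field $k$, an $R$-module $M$ and a prime $\p$ such that $\vpd_RM<\infty$ and $\ucidim_{R_\p}M_\p=\infty$.
\end{enumerate}
\end{thm}
\begin{proof}
In both cases we choose a local domain $D$ with residue field $k$ and field of fractions $K$, and a point $a$ over $A=D[x]/(x^2)$, encoded by a realization $\ell$. We put
\[
R=R(A,\ell),\qquad M=R/xR,\qquad \p=(x,z,y,y').
\]
Then $R_\p=R(A_K,\ell)$, where $A_K=K[x]/(x^2)$.

(i). Let $D=k[u]_{(u)}$, let $X$ be defined by
\[
w^2-x^2w=x^4u,
\]
and let $a$ be the point $(x,u,w)=(x,u,0)$. By Hensel's lemma there is $\omega\in k[[u]]$ with $\omega^2-\omega=u$. For $P=k[[u,x]]$ we have $P/(x^2)=\widehat A$, and $(x,u,x^2\omega)\in X(P)$ lifts $a$. So $\vpd_RM<\infty$ by Theorem \ref{universality}. The same point, with $P=k((u))[[x]]$, gives $\ucidim_{R_\p}M_\p<\infty$.

Suppose that $\vpd_{R_\p}M_\p<\infty$. Theorem \ref{universality} and Lemma \ref{squares} give a local ring $\bar P$ and a lift $(\tilde x,\tilde u,\tilde w)\in X(\bar P)$ of $a$, with $\tilde x$ a non-zerodivisor and $\bar P/(\tilde x^2)=A_K$. Since $\tilde w$ lifts $0$, we can write $\tilde w=\tilde x^2\tilde\omega$. Cancelling $\tilde x^4$ gives $\tilde\omega^2-\tilde\omega=\tilde u$. Modulo $\tilde x$, we obtain a solution of $\omega^2-\omega=u$ in $K=k(u)$. There is none, because $u$ has a simple pole at infinity and every pole of $\omega^2-\omega$ has even order.

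(ii). A complete local ring of positive depth that contains a field is the completion of a local domain \cite{Lech}. Choose $D$ with $\widehat D=k[[u,t]]/(t^2)$. Let $X$ be defined by \eqref{cusp} and let $a=(x,0)$. For $P=k[[u,x,t]]/(t^2-x^3)$ we have $P/(x^2)=\widehat A$, the element $x$ is $P$-regular, and $(x,x^2t)\in X(P)$ lifts $a$. So $\vpd_RM<\infty$. On the other hand, $R_\p$ is one of the rings constructed in the proof of Theorem \ref{separation}, over the field $K$. Hence $\ucidim_{R_\p}M_\p=\infty$.
\end{proof}

\section{The closed fibre}

We begin with the positive half of the answer to question (iii). It does not depend on the previous sections, and the residue field may be finite.

\begin{thm}\label{gorFibre}
Every module $M$ of finite complete intersection dimension over a local ring $R$ has an adapted quasi-deformation whose closed fibre is artinian and Gorenstein.
\end{thm}
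\begin{proof}
Let $R\to R'\leftarrow Q$ be adapted to $M$. As in \cite{SW}, localize $R'$ and $Q$ at a prime minimal over $\m_RR'$, and complete. We may thus assume that $Q$ is complete and that the closed fibre $F$ is artinian.

Take a Cohen factorization $R\to S\to R'$. Let $n$ be the dimension of the regular ring $\bar S=S/\m_RS$, and let $E$ be a minimal free resolution of $R'$ over $S$. Since $S$ and $R'$ are flat over $R$, the complex $E/\m_RE$ is a minimal resolution of $F$ over $\bar S$. So $E$ has length $n$, and the dual of $E/\m_RE$ is a resolution of the canonical module $\omega_F=\Ext^n_{\bar S}(F,\bar S)$.

Apply \cite[22.5]{Mat} successively to the differentials of $\mathrm{Hom}_S(E,S)$. This shows that the complex is a resolution of the $R'$-module $D=\Ext^n_S(R',S)$, that $D$ is flat over $R$, and that $D/\m_RD=\omega_F$. By adjunction and biduality,
\[
\RHom_{R'}(D,D)\simeq\RHom_{R'}\big(D,\RHom_S(R',S)\big)[n]\simeq\RHom_S(D,S)[n]\simeq R' .
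\]
In particular $\Ext^2_{R'}(D,D)=0$, so $D$ lifts to a $Q$-module $\widetilde D$ as in \pr{LM}. The trivial extensions then form a quasi-deformation
\[
R\longrightarrow R'\ltimes D\longleftarrow Q\ltimes\widetilde D .
\]
It is adapted to $M$ by \pr{BC}. Its closed fibre $F\ltimes\omega_F$ is artinian, and is Gorenstein by \cite[3.3.6]{BH}.
\end{proof}

For the negative half we recast Theorem \ref{universality}. In the next statement, an artinian $F$ means that $P$ is a Cohen-Macaulay $T$-algebra with system of parameters $x$. So finiteness of complete intersection dimension contains the problem of finding small Cohen-Macaulay algebras.

\begin{prop}\label{smallCM}
Let $k$ be an infinite field, $c\ge2$, and $T$ a finitely generated $\ZZ[x_1,\dots,x_c]$-algebra. There is a flat local algebra $R$, essentially of finite type over $A=k[x_1,\dots,x_c]/(x_1^2,\dots,x_c^2)$, such that for every complete local ring $F$ the following are equivalent:
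\begin{enumerate}
\item[(i)] The $R$-module $R/(x)$ has an adapted complete quasi-deformation with closed fibre $F$.
\item[(ii)] There is a complete local $T$-algebra $P$ such that $x_1,\dots,x_c$ is a regular sequence in $\m_P$, the ring $P/(x_1^2,\dots,x_c^2)$ admits a $k$-algebra structure, and $P/(x)\cong F$.
\end{enumerate}
\end{prop}
\begin{proof}
Write $T=\ZZ[x,t_1,\dots,t_n]/(g_1,\dots,g_r)$, and let $d\ge1$ bound the degrees of the $g_q$ in the variables $t$. Let $X$ be defined, in variables $x_i,v_j,w_j$, by the polynomial equations
\[
x_2^2v_j=x_1^2w_j\quad(1\le j\le n),\qquad x_1^{2d}\,g_q(x,v/x_1^2)=0\quad(1\le q\le r).
\]
Then $a=(x,0,0)$ is a point of $X(A)$. Let $R=R(A,\ell)$, where $\ell$ encodes $a$.

(ii) $\Rightarrow$ (i). Put $A'=P/(x_1^2,\dots,x_c^2)$. Since $x$ is $P$-regular, the associated graded ring of $A'$ along $(x)$ is $F\otimes_kA$. So $A'$ is flat over $A$, by the local criterion. The quasi-deformation $A\to A'\leftarrow P$ is adapted to $A/(x)$, and $(x,x_1^2t,x_2^2t)\in X(P)$ lifts $a$. Now apply Theorem \ref{universality}.

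(i) $\Rightarrow$ (ii). Theorem \ref{universality} and Lemma \ref{squares} give a complete local ring $P$ and a lift $(\tilde x,\tilde v,\tilde w)\in X(P)$ of $a$. Here $\tilde x$ is a regular sequence, and $P/(\tilde x_1^2,\dots,\tilde x_c^2)$ is a flat $A$-algebra with closed fibre $F$. The first equations give $\tilde v_j=\tilde x_1^2t_j$ for some $t_j\in P$. The others then give $g_q(\tilde x,t)=0$, so $P$ is a $T$-algebra.
\end{proof}

\begin{thm}\label{noCI}
Let $k$ be an infinite field. There are a local ring $R$, essentially of finite type over $k$, and a cyclic $R$-module of complete intersection dimension $0$ that has no adapted quasi-deformation whose closed fibre is a complete intersection.
\end{thm}
\begin{proof}
Let $T$ be the quotient of $\ZZ[x_1,\dots,x_4,t_1,t_2]$ by the $2\times2$ minors of
\[
\mu=\begin{pmatrix}x_1&t_1+x_2&t_2+x_3\\ t_1&t_2&x_4\end{pmatrix}.
\]
Let $R$ be given by Proposition \ref{smallCM}. The entries of $\mu$ are independent variables, and modulo $(x)$ its minors generate $(t_1,t_2)^2$. So the completion of $T\otimes k$ at the origin is a Cohen-Macaulay ring of dimension $4$ with system of parameters $x$. Thus $\cidim_RR/(x)$ is finite. It is $0$ by \pr{QD}, because $R$ is flat over the artinian ring $A$.

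Suppose that some adapted quasi-deformation has a complete intersection as its closed fibre. Then the $T$-algebra $P$ of Proposition \ref{smallCM} is a complete intersection. Localizing at a minimal prime of $(x)$ and completing, we may assume that $\dim P=4$ and that $(x)$ is $\m_P$-primary. The entries of $\mu$ then generate an $\m_P$-primary ideal.

On the punctured spectrum of $P$, the matrix $\mu$ has a locally invertible entry everywhere, and its minors vanish. So its image is an invertible sheaf, which is trivial by \pr{PF}. As $\mathrm{depth}\,P\ge2$, every function on the punctured spectrum comes from $P$. Hence $\mu_{ij}=r_is_j$ for some $r_1,r_2,s_1,s_2,s_3\in P$. All these products lie in $\m_P$, so either all $r_i$ or all $s_j$ do. An $\m_P$-primary ideal is therefore contained in a proper ideal with at most three generators. This contradicts $\dim P=4$.
\end{proof}

\begin{rem}
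A quasi-deformation cannot always be kept in equal characteristic either. Let $k$ have characteristic $p>0$, and take $T=\ZZ[x_1,x_2]/(x_1^2-p)$. Condition (ii) of Proposition \ref{smallCM} holds for $P=V[[x_1,x_2]]/(x_1^2-p)$, where $V$ is a Cohen ring of $k$. So $R/(x)$ has finite complete intersection dimension over the $k$-algebra $R$. However, for every adapted quasi-deformation $R\to R'\leftarrow Q$, the ring $\widehat Q$ has a non-zero quotient on which $p$ is a non-zerodivisor.
\end{rem}

\section{Classes of complete intersection homomorphisms}\label{secClasses}

We recall the definitions from \cite{AM}, using \cite[Lemma 2.6]{AM} for the class \emph{fci}.

\begin{defn}
Let $f\colon A\to B$ be a local homomorphism, and $l$ the residue field of $B$. It is called:
\begin{enumerate}
\item[(i)] \emph{ci} if $\HH_n(A,B,l)=0$ for $n\ge2$, and \emph{qci} if this holds for $n\ge3$;
\item[(ii)] \emph{rci} if there are a regular factorization $A\to S\to\widehat B$ and a surjection of local rings $Q\to S$ such that the kernels of $Q\to S$ and $Q\to\widehat B$ are generated by regular sequences;
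\item[(iii)] \emph{fci} if there are a quasi-deformation $A\to A'\leftarrow Q$ and a maximal ideal of $B\otimes_AA'$ lying over $\m_B$ and $\m_{A'}$, with residue field $l'$, such that $\HH_n(Q,B\otimes_AA',l')=0$ for $n\ge2$;
\item[(iv)] \emph{mci} if it is \emph{qci} and the integer
\[
\mathrm d(f)=\dim_l\HH_2(S,\widehat B,l)-\dim_l\HH_1(S,\widehat B,l)+\dim S-\dim B
\]
is zero. This integer does not depend on the regular factorization $A\to S\to\widehat B$.
\end{enumerate}
Following \cite{BM,SW}, we say that $f$ has \emph{finite complete intersection dimension} if $\cidim_S\widehat B<\infty$ for some Cohen factorization.
\end{defn}

We need two facts from \cite{AM}. First, a surjection $A\to A/I$ is \emph{fci} if and only if the first Koszul homology of $I$ is free over $A/I$ and $\cidim_A(A/I)<\infty$ \cite[Proposition 2.8]{AM}. Second, if $f$ is \emph{qci} and $J$ is the kernel of $S\to\widehat B$, then by \cite[Lemma 3.7]{AM}
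\begin{equation}\label{defect}
\mathrm d(f)=\dim S-\dim B-\mathrm{grade}(J)\ge0 .
\end{equation}

The difficulty in the next theorem is that $B\otimes_AA'$ need not be noetherian.

\begin{thm}\label{fcimci}
Every \emph{fci} homomorphism $f\colon A\to B$ is \emph{mci}. In particular, $A$ is Cohen-Macaulay if and only if $B$ is.
\end{thm}
\begin{proof}
The last assertion follows from the first by \cite[Theorem 3.8]{AM}. Since $f$ is \emph{qci} \cite[Proposition 2.2]{AM}, by \eqref{defect} it suffices to prove $\mathrm d(f)\le0$.

Let $A\to A'\leftarrow Q$ and $l'$ be as in the definition. Let $\fe$ be the kernel of $Q\to A'$, generated by a regular sequence of length $e$. The Jacobi-Zariski sequence shows that the connecting map
\[
\partial\colon\HH_2(A,B,l')=\HH_2(A',B\otimes_AA',l')\longrightarrow\HH_1(Q,A',l')
\]
is injective. This is all that we shall use. The source and target of $\partial$, the integer $\mathrm d(f)$ and the ring $(B\otimes_AA')/(\m_B,\m_{A'})$ do not change when $A$, $B$, $A'$ and $Q$ are completed. So we assume that these four rings are complete.

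Write $A$ as a quotient of a power series ring $V$ over a Cohen ring. The map $V\to A'$ lifts to a local homomorphism $V\to Q$ \cite[$0_{\rm IV}$.19.8.6]{EGA}. Take a Cohen factorization $V\to W\to B$ and put $S=A\otimes_VW$. Then $A\to S\to B$ is a Cohen factorization of $f$. Let $\mathfrak n$ be the kernel of $Q\otimes_VW\to l'$, and set
\[
\Lambda=(Q\otimes_VW)_{\mathfrak n},\qquad \Gamma=\Lambda/\fe\Lambda=(A'\otimes_AS)_{\mathfrak n},\qquad C=\Gamma\otimes_SB .
\]
These local rings need not be noetherian. However, $\Lambda$ is flat over $Q$, the ring $\Gamma$ is flat over $S$, and the kernel $\mathfrak c$ of $\Lambda\to C$ is finitely generated.

We count the generators of $\mathfrak c$. Put $h_i=\dim_l\HH_i(S,B,l)$. By flat base change, $\HH_i(\Gamma,C,l')=\HH_i(S,B,l')$. There is a commutative square
\[
\begin{tikzcd}
\HH_2(A,B,l')\arrow[r,"\partial"]\arrow[d]&\HH_1(Q,A',l')\arrow[d]\\
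\HH_2(\Gamma,C,l')\arrow[r]&\HH_1(\Lambda,\Gamma,l').
\end{tikzcd}
\]
Its left arrow is bijective by \cite[Lemma 1.7]{Aann}, and its right arrow is bijective by flat base change. So the Jacobi-Zariski sequence of $\Lambda\to\Gamma\to C$ ends with
\[
0\to\HH_2(\Gamma,C,l')\to\HH_1(\Lambda,\Gamma,l')\to\mathfrak c\otimes_\Lambda l'\to\HH_1(\Gamma,C,l')\to0 .
\]
By Nakayama's lemma, $\mathfrak c$ is generated by $e+h_1-h_2$ elements.

Let $F=A'/\m_AA'$ and $\fb=\m_Q\Lambda+\m_W\Lambda$. Add to the generators of $\mathfrak c$ lifts of systems of parameters of $B$ and of $F$. We obtain an ideal with the same radical as $\fb$, so
\begin{equation}\label{cd}
\HH^i_\fb(\Lambda)=0\quad\text{for}\quad i>e+h_1-h_2+\dim B+\dim F .
\end{equation}

On the other hand, let $q_1,\dots,q_d$ be a system of parameters of $Q$. Let $t_1,\dots,t_r\in W$ lift a regular system of parameters of $W/\m_VW$. Then
\[
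d=e+\dim A+\dim F,\qquad r=\dim S-\dim A,
\]
and $(q,t)\Lambda$ has the same radical as $\fb$. Computing with \v Cech complexes gives
\[
\HH^{d+r}_\fb(\Lambda)=\big(\HH^d_{(q)}(Q)\otimes_V\HH^r_{(t)}(W)\big)_{\mathfrak n}.
\]
The sequence $t$ is $W$-regular and $W/(t)$ is flat over $V$ \cite[22.5]{Mat}. So $\HH^r_{(t)}(W)$ has an increasing exhaustive filtration whose quotients are copies of this flat $V$-module. It follows that $\HH^{d+r}_\fb(\Lambda)$ contains $\HH^d_{(q)}(Q)\otimes_Q\Lambda/(t)$. This module is non-zero, because $\HH^d_{(q)}(Q)\ne0$ and $\Lambda/(t)$ is faithfully flat over $Q$. Comparing with \eqref{cd}, we get $\dim S\le h_1-h_2+\dim B$, that is, $\mathrm d(f)\le0$.
\end{proof}

To apply our examples, we have to pass from factorizations back to modules.

\begin{lem}\label{factor}
Let $B=R/I$ be a quotient of a local ring $R$, and $R\to S\to\widehat B$ a regular factorization. If a quasi-deformation $S\to S'\leftarrow Q$ is adapted to $\widehat B$, then $R\to S'\leftarrow Q$ is adapted to $B$. Consequently:
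\begin{enumerate}
\item[(i)] if $R\to B$ is \emph{rci}, then $\ucidim_RB<\infty$;
\item[(ii)] if $R\to B$ has finite complete intersection dimension, then $\cidim_RB<\infty$.
\end{enumerate}
\end{lem}
\begin{proof}
The kernel of $S\to\widehat B$ maps onto the maximal ideal of the regular ring $S/\m_RS$. So it contains a sequence $t$ that lifts a regular system of parameters of that ring. As $S/IS$ is flat over $B$, the sequence $t$ is regular on $S/IS$ \cite[22.5]{Mat}. The surjection $S/(I,t)\to\widehat B$ is bijective modulo $\m_B$, and $\widehat B$ is flat over $B$. Hence it is bijective.

By flatness, $t$ is regular on $S'/IS'$, with quotient $\widehat B\otimes_SS'$. This quotient has finite projective dimension over $Q$, and therefore so does $S'/IS'$. This proves the first assertion and (ii). For (i), take $S'=S$.
\end{proof}

\begin{thm}\label{composition}
Let $k$ be an infinite field. There are surjections $R\to R_1\to R_2$ of local rings, essentially of finite type over $k$, such that both maps are \emph{rci} and have finite complete intersection dimension, while their composition is not \emph{fci} and does not have finite complete intersection dimension.
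\end{thm}
\begin{proof}
Let $A=k[x_1,x_2]/(x_1^2,x_2^2)$, let $X$ be defined by $x_1^2x_2^2=0$, and let $\ell$ encode $a=(x_1,x_2)$. Put
\[
R=R(A,\ell),\qquad R_1=R/(x_1),\qquad R_2=R/(x_1,x_2).
\]

The point $a$ lifts to $P=k[[x_1,x_2]]/(x_2^2)$, so $\ell$ lifts to a realization $\tilde\ell$ over $P$. Let $Q$ be the completion of $R(P,\tilde\ell)$. Then $x_1$ is $Q$-regular, $\widehat R=Q/(x_1^2)$ and $\widehat{R_1}=Q/(x_1)$. The factorization $R\to\widehat R\to\widehat{R_1}$ thus shows that $R\to R_1$ is \emph{rci} and has finite complete intersection dimension.

The same argument applies to $R_1\to R_2$. Indeed, $R_1=R(k[x_2]/(x_2^2),\ell)$, and the point $(0,x_2)$ lifts to $k[[x_2]]$.

Suppose that $\cidim_RR_2<\infty$. Theorem \ref{universality} and Lemma \ref{squares} give a local ring with a regular sequence $\tilde x_1,\tilde x_2$ such that $\tilde x_1^2\tilde x_2^2=0$, which is absurd. So $\cidim_RR_2=\infty$. We conclude by \cite[Proposition 2.8]{AM} and Lemma \ref{factor} (ii).
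\end{proof}

We can now give the complete picture for the three classes of \cite{AM}.

\begin{prop}\label{summary}
For local homomorphisms of noetherian local rings one has
\[
ci\strict rci\strict fci\strict mci\;\Rightarrow\; qci.
\]
The complete intersection, Gorenstein and Cohen-Macaulay properties ascend and descend along \emph{rci}, \emph{fci} and \emph{mci} homomorphisms. Of these three classes, only the last is closed under composition.
\end{prop}
\begin{proof}
The implications \emph{ci} $\Rightarrow$ \emph{rci} $\Rightarrow$ \emph{fci} and \emph{mci} $\Rightarrow$ \emph{qci} are in \cite[Proposition 4.6]{AM}. So is the fact that \emph{rci} does not imply \emph{ci}. Ascent and descent along \emph{mci} homomorphisms are \cite[Proposition 3.6 and Theorem 3.8]{AM}. The remaining points are as follows.
\begin{enumerate}
\item[(a)] \emph{fci} $\Rightarrow$ \emph{mci} is Theorem \ref{fcimci}. It extends ascent and descent to all three classes.
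\item[(b)] \emph{fci} $\nRightarrow$ \emph{rci}. Consider the map $R\to R/xR$ of Theorem \ref{separation}. The first Koszul homology $(0:x)\cong R/xR$ is free and the complete intersection dimension is finite, so the map is \emph{fci}. It is not \emph{rci}, by Lemma \ref{factor} (i).
\item[(c)] By \cite[Proposition 3.3]{AM}, a homomorphism is \emph{mci} exactly when it is \emph{qci} and its source and target have the same complete intersection defect. By the Jacobi-Zariski sequence, this condition is preserved by composition. The other two classes are not closed under composition, by Theorem \ref{composition}.
\item[(d)] \emph{mci} $\nRightarrow$ \emph{fci}. The composition in Theorem \ref{composition} is \emph{mci}, by (a) and (c), but is not \emph{fci}. Another example is contained in the proof of \cite[Proposition 4.6]{AM}.\qedhere
\end{enumerate}
\end{proof}

\end{document}
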